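\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}

\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\V{{\mathbf V}}
\def\I{{\mathbf I}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\wdeg}{wdeg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}

\title{Furstenberg sets in finite fields: Sharp bounds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K(q,n,k,m)$ be the least size of a subset of $\F_q^n$ that has at least $m$ points on some translate of every $k$-dimensional subspace. Ellenberg and Erman bounded it below by a multiple of $m^{n/k}$, and Dhar, Dvir and Lund improved the constant. We show that for $q$ prime and all $2\le m\le q^k$ its order is $m(q\min\{m,q\})^{(n-k)/2}$, with constants depending only on $n-k$. The case $k=1$ is a conjecture of Zhang, previously known in dimensions two and three. The same formula holds over every finite field of characteristic $p$ once $m$ exceeds a constant multiple of $q/p$, and this threshold is optimal up to the constant.
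\end{abstract}

\section{Introduction}

Throughout, $\F_q$ is a finite field of characteristic $p$, the integers $k,n$ satisfy $1\le k<n$, and $r=n-k$. Constants implied by $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $r$.

\begin{define}[Furstenberg Sets]
We call $S\subseteq\F_q^n$ {\em $(k,m)$-Furstenberg} if every $k$-dimensional linear subspace has a translate containing at least $m$ points of $S$. For $m\le q^k$, the least size of such a set is written $K(q,n,k,m)$.
\end{define}

The case $k=1$, $m=q$ is Wolff's finite field Kakeya problem \cite{Wol99}. Dvir's solution \cite{Dvi09} gives $K(q,n,1,m)\gtrsim m^n$. For general $k$, Ellenberg and Erman \cite{EE16} proved $K(q,n,k,m)\ge C_{n,k}m^{n/k}$. Dhar, Dvir and Lund \cite{DDL24} obtained $C_{n,k}=\Omega(16^{-n\ln(n/k)})$, and they improved this again in \cite{DDL21}. We record three of their bounds.

\begin{thm}[{\cite[Theorems 1 and 2]{DDL21}, \cite[Theorem 1.4]{DDL24}}]\label{thm:known}
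Let $2\le m\le q^k$. Then:
\begin{enumerate}
\item $K(q,n,k,m)\ge 2^{-n}m^{n/k}$.
\item $K(q,n,k,m)\ge \frac12 mq^r$ if $m\ge 2^{r+9}q$.
\item $K(q,n,k,m)^2\ge q^r m(m-1)$.
\end{enumerate}
\end{thm}

Every set of $mq^r$ points is $(k,m)$-Furstenberg, so the second bound has the right order. The difficult range is $m<q$. For lines over a prime field and $m=p^\beta$, Zhang \cite{Zha15} constructed sets of size about $p^{(n-1)/2}m^{(n+1)/2}$ and conjectured that this is optimal. He proved a discrete analogue over the reals by polynomial partitioning \cite{Zha17}.

The case $n=2$ of Zhang's conjecture follows from the Szemer\'edi--Trotter theorem in positive characteristic, due to Lewko \cite{Lew26} and to Miao and Xie \cite{MX26}. Pham, Shen, Tran and Xue \cite{PSTX26} obtained the case $n=3$ from an incidence bound of Guth--Katz type. To our knowledge the conjecture was open for every $n\ge4$. Gan's reduction from higher dimensions to the plane \cite{Gan24} concerns a different problem, in which the flats need not have distinct directions. Further bounds for $k$-flats appear in \cite{LZ26}.

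Our main result finds the order of $K(q,n,k,m)$ for all parameters when $q$ is prime.

\begin{thm}[Sharp Furstenberg Bound]\label{thm:main}
For every $r\ge1$ there is a constant $\Lambda_r$ with the following property. Let $n-k=r$ and $2\le m\le q^k$. If $q$ is prime, or if $m\ge\Lambda_r\,q/p$, then
\[K(q,n,k,m)\asymp m\bigl(q\min\{m,q\}\bigr)^{r/2}.\]
\end{thm}

\begin{cor}[Zhang's Conjecture]
For all $n\ge2$ and $2\le m\le p$, every $(1,m)$-Furstenberg set $S\subseteq\F_p^n$ satisfies $|S|\gtrsim p^{(n-1)/2}m^{(n+1)/2}$.
\end{cor}

For instance, when $k=1$ and $m\asymp\sqrt p$, Theorem~\ref{thm:known} gives $p^{n/2}$ and the true order is $p^{(3n-1)/4}$.

The threshold in Theorem~\ref{thm:main} cannot be lowered to $q/p$. At that value, Example~\ref{ex:frob} is smaller than the formula by a factor of order $p^{r/2}$. In the plane, the lower bound above the threshold can also be read off from Yu's refinement \cite{Yu26} of the Szemer\'edi--Trotter theorem. Combining his result with a construction, we also settle the case of small $m$ over non-prime fields.

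\begin{thm}[Small $m$]\label{thm:small}
Let $q=p^\nu$ with $\nu\ge2$, and let $2\le m\le p$. Then $K(q,n,k,m)\asymp mq^{r/2}$ if $\nu r$ is even, and $K(q,n,k,m)\asymp m^{3/2}q^{r/2}$ if $\nu r$ is odd.
\end{thm}

We leave two questions open. For non-prime $q$, our theorems do not cover $p<m<\Lambda_rq/p$. Also, our constants deteriorate faster than exponentially in $r$, so Theorem~\ref{thm:known} can still be the better bound when $r$ grows.

\subsection{Key ideas and comparison with earlier proofs}

The problem reduces to lines in $\F_q^{r+1}$. As in \cite{Lew26,MX26,PSTX26}, we lift each line by recording its slope, weight the slope variables differently from the others, and expand polynomials along the lines through a point. Wronskians are used in \cite{PSTX26} to control exceptional incidences, and they play the same role here.

In high dimension the lifted lines may cluster on subvarieties of many dimensions. We avoid classifying these. Instead we pass to a subset that is cut out transversally, along most of its lines, by $2r$ equations whose degrees $\tau_1\le\dots\le\tau_{2r}$ have nearly the smallest product allowed by B\'ezout's theorem. Related converses to B\'ezout's theorem are due to Chardin and Philippon \cite{CP99} and to Walsh \cite{Wal20}, and we use the same Hilbert function estimates.

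The main observation is that any $c$ of these equations impose at least $c/2$ independent conditions on the slopes through a typical point. The number of lines through that point is then controlled by $\tau_1\tau_3\cdots\tau_{2r-1}\le(\tau_1\tau_2\cdots\tau_{2r})^{1/2}$. This is the square root in Theorem~\ref{thm:main}. Passing to the subset loses more than a constant factor only when the $\tau_j$ are unbalanced. In that case the distinctness of the directions yields a gain that pays for the loss.

\subsection{Organization}

Section~\ref{sec:prelim} collects algebraic tools, and Section~\ref{sec:red} reduces the lower bound to a statement about lines. Section~\ref{sec:eq} constructs the equations, Section~\ref{sec:inc} turns them into an incidence bound, and Section~\ref{sec:flat} treats the case where they impose exactly $c/2$ conditions. These parts are combined in Section~\ref{sec:proof}. Section~\ref{sec:con} contains the constructions and the proof of Theorem~\ref{thm:small}.

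\section{Preliminaries}\label{sec:prelim}

\subsection{Varieties and degrees}

Let $\F$ be the algebraic closure of $\F_q$. A {\em variety} is an affine algebraic set over $\F$, possibly reducible or empty. Its degree is the sum of the degrees of its irreducible components. We write $\I(W)$ for the ideal of $W$ and $\V(\cdot)$ for a common zero set. A property holds for a {\em general} choice if it holds on a dense Zariski open set of choices.

We use B\'ezout's inequality $\deg(V\cap V')\le\deg V\deg V'$ \cite{Hei83}. It shows that $r$ polynomials in $r$ variables have at most the product of their degrees as isolated common zeros. Slicing each component along a non-constant coordinate and inducting on dimension, it also gives
\begin{equation}\label{eq:grid}
|V\cap A^r|\le \deg V\cdot|A|^{\dim V}
\end{equation}
for a variety $V\subseteq\F^r$ and a finite non-empty set $A\subset\F$.

\subsection{Hilbert functions}

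For an ideal $I$, let $I_{\le t}$ be the space of its elements of degree at most $t$. Let $H_W(T)$ be the dimension of the space of functions on $W$ given by polynomials of degree at most $T$.

\begin{thm}[Chardin \cite{Cha89}]\label{thm:chardin}
If $W$ has pure dimension $e$, then $H_W(T)\le\deg W\binom{T+e}{e}$.
\end{thm}

The next lemma combines this with a lower bound of the kind found in \cite{CP99}. We prove it in Appendix~\ref{apx}.

\begin{lem}[Degree comparison]\label{lem:compare}
Let $W\subset\F^{N+1}$ have pure codimension $c\le N$, and put $I=\I(W)$. Let $t\ge1$ and $R>N$ be integers, and put $T=Rt$. Let $V$ be a union of irreducible varieties of codimension $b\le c$, each a component of both $\V(I_{\le t})$ and $\V(I_{\le T})$. Let $V'$ be the union of those components of $V$ on which the gradients of $I_{\le T}$ everywhere have rank less than $b$. Then
\[\deg V+\deg V'\le\Bigl(1-\frac NR\Bigr)^{-N-1}\Bigl(\frac{N+1}{T}\Bigr)^{c-b}\deg W.\]
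\end{lem}

\subsection{Wronskians}

The threshold $q/p$ first appears in the following lemma.

\begin{lem}[Zeros of high order]\label{lem:wr}
Let $\Phi\in\F[s,z]$ be non-zero, of degree at most $D<q$ in $s$ and at most $i$ in $z$. Let $\lambda>0$. There are at most $(i+1)(q/p+D/\lambda)$ elements $s_0\in\F_q$ such that $\Phi(s,s_0)$ vanishes to order at least $i+\lambda$ at $s=s_0$.
\end{lem}
\begin{proof}
List the non-zero coefficients of $\Phi$ as a polynomial in $z$. While two members of the list have degrees congruent modulo $p$, cancel the leading term of one by a multiple $\alpha s^{pj}$ of the other, and discard zeros. This ends with polynomials $\psi_1,\dots,\psi_h$, where $h\le i+1$, that generate the same $\F[s^p]$-module. Their degrees are at most $D$ and distinct modulo $p$. Thus
\[\Phi(s,z)=\sum_{j=1}^h G_j(s^p,z)\psi_j(s),\]
where each $G_j$ has degree at most $i$ in $z$. Leading terms in $s$ cannot cancel, so $G_j$ has degree at most $D/p<q/p$ in its first variable. We may assume $G_1\ne0$.

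Let $\Wr$ be the Wronskian of $\psi_1,\dots,\psi_h$, formed with ordinary derivatives. Its top coefficient is a non-zero multiple of the Vandermonde determinant of the degrees. Hence $\Wr\ne0$, and $\deg\Wr\le(i+1)D$. Polynomials in $s^p$ have derivative zero, so the Wronskian of $\Phi(s,s_0),\psi_2,\dots,\psi_h$ is $G_1(s^p,s_0)\Wr$. For $s_0$ as in the statement, this vanishes to order at least $\lambda$ at $s_0$.

So either $\Wr$ has order at least $\lambda$ at $s_0$, or $G_1(s_0^p,s_0)=0$. The first happens at most $(i+1)D/\lambda$ times. In the second case $s_0^p$ is a root of $G_1(w,w^{q/p})$. Distinct monomials of $G_1$ give distinct powers of $w$, so this polynomial is non-zero, and its degree is less than $(i+1)q/p$.
\end{proof}

\section{The reduction to lines}\label{sec:red}

Write points of $\F_q^{r+1}$ as $(s,y)$ with $y\in\F_q^r$. The line $\ell=\{(s,y_\ell+sv_\ell):s\in\F_q\}$ has {\em slope} $v_\ell\in\F_q^r$. Most of the paper is devoted to the following statement.

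\begin{thm}[Line Bound]\label{thm:lines}
There is $\kappa=\kappa(r)>0$ with the following property. Let $A\subseteq\F_q\setminus\{0\}$ have size $a\le\kappa q$, and let $M$ be an integer prime to $p$ with $q/p\le M\le a$. Let $\cL$ be a set of at least $a^r/2$ lines with distinct slopes in $A^r$, each containing at least $(r+1)^3M$ points of $S\subseteq\F_q^{r+1}$. Then $|S|\gtrsim M(Ma)^{r/2}$.
\end{thm}

We pass from flats to lines by a second moment argument, in the spirit of \cite{DDL21,DD24}.

\begin{lem}[Projection]\label{lem:proj}
Let $S\subseteq\F_q^n$ be $(k,m)$-Furstenberg, and put $m_0=\min\{m,q\}$. Some linear image $S'\subseteq\F_q^{r+1}$ of $S$ has at least $m_0/3$ points on a line in each of at least half of all directions.
\end{lem}
\begin{proof}
For each $k$-dimensional subspace $V$, fix $m_0$ points of $S$ in one translate of $V$. Choose a uniformly random pair $U\subset V$ of subspaces of dimensions $k-1$ and $k$. Modulo $U$, the points fixed for $V$ lie on a line with direction $V/U$.

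Given $V$, two distinct points among them coincide modulo $U$ with probability less than $1/q$. So with probability at least $1/2$, at most $2m_0$ ordered pairs of distinct points coincide. By Cauchy--Schwarz there are then at least $m_0^2/(3m_0)$ distinct images. Fix $U$ for which this has conditional probability at least $1/2$, and let $S'$ be the image of $S$ in $\F_q^n/U$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
We may assume $\kappa\le\frac13(r+1)^{-3}$. Put $\Lambda_r=2^{r+11}/\kappa$. If $q$ is prime and $m<\Lambda_r$, use part 3 of Theorem~\ref{thm:known}. If $m\ge2^{r+9}q$, use part 2. In the remaining case $m_0\ge2^{-r-9}m$, so $\kappa m_0\ge4q/p$.

Let $M$ be one of $\lfloor\kappa m_0\rfloor$ and $\lfloor\kappa m_0\rfloor-1$ that is prime to $p$. Fix $A\subseteq\F_q\setminus\{0\}$ of size $a=\lfloor\kappa q\rfloor$. Then $q/p\le\kappa m_0/2\le M\le a$ and $(r+1)^3M\le m_0/3$. Averaging over linear changes of coordinates, we may assume that at least half of the directions $(1,v)$ with $v\in A^r$ are among those given by Lemma~\ref{lem:proj}. Theorem~\ref{thm:lines} now gives $|S|\ge|S'|\gtrsim m(m_0q)^{r/2}$.
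\end{proof}

\section{Equations for lifted lines}\label{sec:eq}

Through Section~\ref{sec:proof} we keep the notation of Theorem~\ref{thm:lines} and put $N=2r$.

\subsection{Lifts and weighted degree}

Give $\F^{N+1}$ the coordinates $(s,y,v)$, with $y,v\in\F^r$. The {\em lift} of $\ell\in\cL$ is the line parametrized by
\[\tilde\ell(s)=(s,\;y_\ell+sv_\ell,\;v_\ell),\qquad s\in\F.\]
A variety in $\F^{N+1}$ is said to contain $\ell$ if it contains the lift. For $X\subseteq\cL$, we write $\I(X)$ for the ideal of the union of the lifts.

Let $\pi(s,y,u)=(s,y,u_1^M,\dots,u_r^M)$. The {\em weighted degrees} of a polynomial and of a variety are
\[\wdeg f=\deg(f\circ\pi),\qquad \wdeg V=\deg\pi^{-1}(V).\]
Thus each $v_i$ has weight $M$. The map $\pi$ is finite and flat, so every component of $\pi^{-1}(V)$ maps onto a component of $V$ of the same dimension. Weighted degree is additive over components and satisfies B\'ezout's inequality. A lift has weighted degree $M^r$. For ideals of $\F[s,y,v]$, the notation $I_{\le t}$ will refer to weighted degree.

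Call a variety {\em admissible} if no component lies in $\{v_1\cdots v_r=0\}$. This holds if every component contains a line of $\cL$. Each $f\in\F[s,y,u]$ is uniquely a sum $\sum_\beta u^\beta(f_\beta\circ\pi)$ over $\beta\in\{0,\dots,M-1\}^r$, and $\wdeg f_\beta\le\deg f$. Above a point with $v_1\cdots v_r\ne0$, the fibre of $\pi$ is a grid of side $M$. Hence for admissible $W$,
\begin{equation}\label{eq:descent}
f\in\I(\pi^{-1}(W))\iff f_\beta\in\I(W)\text{ for all }\beta.
\end{equation}
So the elements of $\I(\pi^{-1}(W))$ of degree at most $t$ generate the same ideal as the pullback of $\I(W)_{\le t}$. Moreover, $d\pi$ is invertible wherever $u_1\cdots u_r\ne0$. Applying Lemma~\ref{lem:compare} to preimages, we conclude that {\em it holds for weighted degrees whenever $W$ and $V$ are admissible}.

\subsection{Stable sets of lines}

For non-empty $X\subseteq\cL$ and $0\le c\le N$, let $D_c(X)$ be the least weighted degree of a variety of pure codimension $c$ containing $X$. Then $D_0=1$ and $D_N=M^r|X|$. Let $\overline D_c(X)$ be the largest log-convex sequence with $\overline D_c\le D_c$ for all $c$. Both sequences are monotone in $X$.

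\begin{define}[Profile and Stability]
The {\em profile} of $X$ is the sequence $\tau_c=\overline D_c(X)/\overline D_{c-1}(X)$, for $1\le c\le N$. Put $B=N+N^3(N+1)$. We call $X$ {\em stable} if, for $0\le c\le N$, every variety $V$ of pure codimension $c$ contains at most
\[\Bigl(\frac{\wdeg V}{\tau_1\cdots\tau_c}\Bigr)^{1/B}|X|\]
lines of $X$.
\end{define}

By construction $1\le\tau_1\le\dots\le\tau_N$ and $\tau_1\cdots\tau_N=M^r|X|$. Also, $D_c(X)=\tau_1\cdots\tau_c$ whenever $c\in\{0,N\}$ or $\tau_c<\tau_{c+1}$.

\begin{lem}[A large stable subset]\label{lem:stable}
There is a stable set $X\subseteq\cL$ such that $\theta=|X|/|\cL|$ and $\Gamma=\max_{1\le c<N}\tau_{c+1}/\tau_c$ satisfy $\theta^{N+1}\Gamma\ge1$.
\end{lem}
\begin{proof}
Choose a non-empty $X\subseteq\cL$ maximizing $|X|^B/\prod_{c=1}^N\overline D_c(X)$. For non-empty $Y\subseteq X$, the ratios $\overline D_c(Y)/\overline D_c(X)$ are at most $1$ and their product is at least $(|Y|/|X|)^B$. So each ratio is at least $(|Y|/|X|)^B$. Taking $Y$ to be the set of lines of $X$ in $V$ proves stability.

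By convexity $\overline D_c(\cL)\le(M^r|\cL|)^{c/N}$. On the other hand, $\overline D_c(X)\ge\tau_1^c$ and $\tau_1\ge\Gamma^{-N}(M^r|X|)^{1/N}$. Hence $\overline D_c(X)/\overline D_c(\cL)\ge\theta\Gamma^{-N^2}$. Comparing $X$ with $\cL$ in the maximization gives $\theta^B\ge\theta^N\Gamma^{-N^3}$, which is the required inequality.
\end{proof}

From now on $X$, $\theta$, $\Gamma$ and $\tau_1,\dots,\tau_N$ are those of this lemma.

\begin{lem}[Few special lines]\label{lem:special}
Let $W$ have pure codimension $c<N$, with $\wdeg W\le\tau_1\cdots\tau_c$. Suppose that $Z$ is cut out by polynomials of weighted degree at most $T$ and contains no component of $W$. Then $W\cap Z$ contains at most $(T/\tau_{c+1})^{1/B}|X|$ lines of $X$.
\end{lem}
\begin{proof}
A general linear combination $\Delta$ of these polynomials vanishes identically on no component of $W$. So $W\cap\V(\Delta)$ is empty or has pure codimension $c+1$, and its weighted degree is at most $T\tau_1\cdots\tau_c$. Apply stability.
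\end{proof}

The distinctness of the slopes restricts the degrees that can occur.

\begin{lem}[Range of degrees]\label{lem:range}
We have $\tau_N\le9ra$. Every non-zero $f\in\I(X)$ has $\wdeg f\ge\theta M/2$.
\end{lem}
\begin{proof}
For $\ell\in X$ put $P_\ell=\prod_{i=1}^r\prod_{\alpha\in A\setminus\{v_{\ell,i}\}}(y_i-\alpha s)$. Its restriction to $\ell$ has degree exactly $r(a-1)$ in $s$, and its restriction to any other line of $X$ has smaller degree. By considering the largest $j$ in a linear relation, we see that the polynomials $s^jP_\ell$ are linearly independent modulo $\I(X)$.

Let $c\ge0$ be least with $\tau_{c+1}=\tau_N$, and let $W$ attain $D_c(X)=M^r|X|/\tau_N^{N-c}$. By \eqref{eq:descent}, the polynomials $u^\beta s^jP_\ell$ with $0\le j<ra$ and $0\le\beta_i<M$ are independent on the preimage of the lifts, and hence on $\pi^{-1}(W)$. Their degrees are less than $3ra$. Theorem~\ref{thm:chardin} gives
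\[ra\,M^r|X|\le D_c(X)(3ra)^{N+1-c}.\]
Thus $\tau_N^{N-c}\le3(3ra)^{N-c}$, which proves the first claim.

For the second, suppose $t=\wdeg f<M$. Then $f$ involves only $s$ and $y$, and its top homogeneous part vanishes at $(1,v_\ell)$ for all $\ell\in X$. By \eqref{eq:grid}, $\theta a^r/2\le|X|\le ta^{r-1}$. So $t\ge\theta a/2\ge\theta M/2$.
\end{proof}

\subsection{Transversal equations}

For a list $f_1,\dots,f_c$, let $J_y$ and $J_v$ be the $c\times r$ matrices of partial derivatives in $y$ and in $v$.

\begin{prop}[Equations at a gap]\label{prop:gap}
There are $C_1,C_2\ge1$, depending only on $r$, with the following property. Call $c\in\{1,\dots,N\}$ a {\em gap} if $c=N$ or $\tau_{c+1}>C_2\tau_c$. For each gap $c$ there exist
\begin{enumerate}
\item a variety $W$ containing $X$, of pure codimension $c$ and weighted degree $\tau_1\cdots\tau_c$, and
\item polynomials $f_1,\dots,f_c\in\I(W)_{\le C_1\tau_c}$ such that, for all but $|X|/(4N)$ lines $\ell\in X$, the matrix $(J_y\mid J_v)$ has rank $c$ at a general point of $\tilde\ell$.
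\end{enumerate}
\end{prop}
\begin{proof}
Let $W$ attain $D_c(X)=\tau_1\cdots\tau_c$, and put $I=\I(W)$. By minimality, every component of $W$ contains a line of $X$. Let $R$ be a large integer. We write $o(1)$ for quantities that tend to $0$ as $R\to\infty$, at a rate depending only on $r$. Put $t_i=R^i\lceil\tau_c\rceil$ and $Z_i=\V(I_{\le t_i})$, so that $Z_0\supseteq Z_1\supseteq\dots\supseteq W$.

\medskip\noindent{\bf a) Isolated components.} We pigeonhole on dimensions, as in Philippon's zero estimates \cite{Phi86}. For $0\le i\le N$ and $b<c$, let $V_{i,b}$ be the union of the common components of $Z_i$ and $Z_{i+1}$ that have codimension $b$ and contain a line of $X$. Lemma~\ref{lem:compare} gives
\[\wdeg V_{i,b}\le(1+o(1))\Bigl(\frac{N+1}{R\tau_c}\Bigr)^{c-b}\tau_1\cdots\tau_c\le o(1)\,\tau_1\cdots\tau_b.\]
By stability, all the $V_{i,b}$ together contain $o(1)|X|$ lines.

Let $W'$ be the union of the components of $W$ that are also components of $Z_{N+1}$. Suppose $\ell\in X$ is not in $W'$, and let $b_i$ be the least codimension of a component of $Z_i$ containing $\ell$. Then $0\le b_0\le\dots\le b_{N+1}<c$, so $b_i=b_{i+1}$ for some $i$. A component of $Z_{i+1}$ of this codimension that contains $\ell$ is also a component of $Z_i$. Thus $\ell$ lies in $V_{i,b_i}$. It follows that $W'$ contains $(1-o(1))|X|$ lines, and stability gives $\wdeg W'\ge(1-o(1))\wdeg W$.

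\medskip\noindent{\bf b) Reduced components.} The components of $W'$ are components of $Z_{N+2}$ as well. Apply Lemma~\ref{lem:compare} with $V=W'$, $b=c$ and $T=t_{N+2}$. It shows that the components of $W'$ on which the gradients of $I_{\le T}$ have rank less than $c$ have total weighted degree $o(1)\wdeg W$. By stability they contain $o(1)|X|$ lines. Let $W''$ be the union of the other components of $W'$. Fix $R$ so that $W''$ contains all but $|X|/(8N)$ lines, and put $C_1=2R^{N+2}$.

\medskip\noindent{\bf c) Choice of equations.} For general $f_1,\dots,f_c\in I_{\le T}$, the full Jacobian has rank $c$ at a general point of each component of $W''$. If $c=N$, these components are the lifts themselves. If $c<N$, apply Lemma~\ref{lem:special} to $W''$ and the $c\times c$ minors, which have weighted degree at most $NC_1\tau_c$. With $C_2=NC_1(8N)^B$, the rank is less than $c$ along at most $|X|/(8N)$ lines in $W''$.

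Finally, differentiating $f_j(\tilde\ell(s))=0$ shows that along a lift the $s$-column of the Jacobian is a combination of the $y$-columns. Deleting it does not change the rank.
\end{proof}

\section{Counting incidences using Wronskians}\label{sec:inc}

Let $\sigma$ be a new variable. For $\ell\in X$, let $\rho_\ell(d)$ be the rank over $\F(s,\sigma)$ of the vectors
\[(\nabla_vf+\sigma\nabla_yf)(\tilde\ell(s)),\qquad f\in\I(X)_{\le d}.\]
The rank of $J_v+\sigma J_y$ is at least that of $J_v$ and at least that of $J_y$, as the extreme coefficients of its minors show. So every line on which the matrix of Proposition~\ref{prop:gap} has rank $c$ satisfies
\begin{equation}\label{eq:half}
\rho_\ell(C_1\tau_c)\ge c/2.
\end{equation}

\begin{lem}[Incidence bound]\label{lem:inc}
Let $M\le d_i<q/r$ for $1\le i\le r$. Let $X'\subseteq X$, and suppose that $\rho_\ell(d_i)\ge i$ for all $\ell\in X'$ and all $i$. Then
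\[|S|\ge\frac{M^{r+1}|X'|}{(r+2)^r\,d_1\cdots d_r}.\]
\end{lem}
\begin{proof}
Fix $\ell\in X'$ and $i$. Choose $f_1,\dots,f_i\in\I(X)_{\le d_i}$ such that the matrix $(J_v+\sigma J_y)(\tilde\ell(s))$ has a non-zero $i\times i$ minor $\Psi(s,\sigma)$. The polynomial $\Phi(s,z)=\Psi(s,s-z)$ is non-zero, of degree at most $id_i<q$ in $s$ and at most $i$ in $z$.

Call a point $x=(s_0,y_0)$ of $\ell$ {\em bad for $i$} if $\Psi(s_0+\sigma,\sigma)=\Phi(s_0+\sigma,s_0)$ has order at least $i+d_i/M$ at $\sigma=0$. By Lemma~\ref{lem:wr}, there are at most $(i+1)(q/p+iM)\le(r+1)^2M$ such points. So at least $M$ points $x\in S\cap\ell$ are bad for no $i$. We call these pairs $(x,\ell)$ {\em good}. There are at least $M|X'|$ good pairs.

Let $U_x$ be the set of slopes of the lines of $X$ through $x=(s_0,y_0)$. Let $E_{x,i}$ be the space of polynomials in $v$ of ordinary degree at most $(r+2)d_i/M$ that vanish on $U_x$. We claim that if $(x,\ell)$ is good, then the gradients of $E_{x,i}$ at $v_\ell$ span a space of dimension at least $i$. With $f_1,\dots,f_i$ as above, expand
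\[f_h(s_0+\sigma,\;y_0+\sigma v,\;v)=\sum_{j\ge0}\sigma^jf_{h,j}(v).\]
For $v\in U_x$ the left side vanishes identically in $\sigma$, so each $f_{h,j}$ vanishes on $U_x$. Also $\deg f_{h,j}\le d_i/M+j$. Hence $f_{h,j}\in E_{x,i}$ for $j<i+d_i/M$. Differentiating in $v$ gives
\[(\nabla_vf_h+\sigma\nabla_yf_h)(\tilde\ell(s_0+\sigma))=\sum_{j\ge0}\sigma^j\nabla f_{h,j}(v_\ell).\]
If the vectors $\nabla f_{h,j}(v_\ell)$ with $j<i+d_i/M$ spanned fewer than $i$ dimensions, every $i\times i$ minor of this matrix would have order at least $i+d_i/M$ in $\sigma$. Then $x$ would be bad for $i$. This proves the claim.

By the claim, for each good pair $(x,\ell)$ we can successively choose $g_i\in E_{x,i}$, for $1\le i\le r$, with independent gradients at $v_\ell$. A general choice of $(g_1,\dots,g_r)$ therefore works for all good pairs at $x$ at once. The corresponding slopes are isolated common zeros of the $g_i$. By B\'ezout's inequality, $x$ lies in at most $(r+2)^rd_1\cdots d_r/M^r$ good pairs. Summing over $x\in S$ proves the lemma.
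\end{proof}

\section{Flat components}\label{sec:flat}

Equality in \eqref{eq:half} can occur, for example for the equations of the family of all lines in an affine subspace. The next lemma shows that a variety with this behaviour contains few lines with distinct slopes.

\begin{lem}[Flat components]\label{lem:flat}
Let $V$ be an admissible irreducible variety of codimension $c$, where $0<c<N$. Let $f_1,\dots,f_c\in\I(V)$ have degree less than $p$ in $v$. Suppose that $(J_y\mid J_v)$ has rank $c$ over the function field $\F(V)$, and that $J_v+\sigma J_y$ has rank at most $c/2$ over $\F(V)(\sigma)$. Then $V$ contains at most $M^{-r}(Ma)^{(N-c)/2}\wdeg V$ lines of $\cL$.
\end{lem}
\begin{proof}
Over $\F(V)$, each of $J_y$, $J_v$ and $J_y+J_v$ has rank at most $c/2$. So the column spaces of $J_y$ and $J_v$ are complementary and have dimension $c/2$. Put $g=r-c/2$, so that $\dim V=2g+1$. The space $\ker(J_y+J_v)=\ker J_y\cap\ker J_v$ has dimension at least $g$. Hence $\ker J_y=\ker J_v$.

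After permuting the indices, this kernel is $\{(w,Gw)\}$ for an $(r-g)\times g$ matrix $G$ over $\F(V)$. Split $y=(y',y'')$ and $v=(v',v'')$ accordingly. The columns of $(J_y\mid J_v)$ indexed by $y''$ and $v''$ form an invertible matrix.

Let $z_0=(s_0,y_0,v_0)$ be a general point of $V$. Near $z_0$ the equations $f_j=0$ define $V$. Fixing $s=s_0$, we solve them by formal power series $y''=\phi(y',v')$ and $v''=\psi(y',v')$ centred at $(y_0',v_0')$. The chain rule and the description of the kernels give
\[\frac{\partial\phi}{\partial y'}=G=\frac{\partial\psi}{\partial v'},\qquad \frac{\partial\phi}{\partial v'}=0=\frac{\partial\psi}{\partial y'}.\]
It follows that $\partial_{v'_i}\partial_{v'_j}\psi=\partial_{v'_i}\partial_{y'_j}\phi=0$ for all $i,j$. So $\psi(y_0',v')$ has no terms of degrees $2,\dots,p-1$ in $v'-v_0'$. Each $f_j$ therefore vanishes to order at least $p$ at $z_0$ on the affine space
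\[\{(s_0,\;y_0,\;v_0+(w,G(z_0)w)):w\in\F^g\}.\]
Since $f_j$ has degree less than $p$ in $v$, it vanishes on this whole space. Thus the space lies in $V$.

Let $Y\subseteq\F^{r+1}$ be the closure of the projection of $V$ to the coordinates $(s,y)$. We have just shown that $(s,y,v)\mapsto(s,y,v')$ maps $V$ dominantly to $Y\times\F^g$. The point $z_0$ is isolated in its fibre, because the $v''$-columns are independent. Hence $\dim Y=g+1$.

Now consider the linear map $(s,y,u)\mapsto(s,y,u')$ from $\pi^{-1}(V)$ to $Y\times\F^g$. Its general fibre is finite. That fibre has at least $M^{r-g}$ points, since each coordinate of $v''$ has $M$ distinct $M$th roots. Pulling back a general affine subspace of codimension $2g+1$ and using B\'ezout's inequality, we get $\wdeg V\ge M^{r-g}\deg Y$.

A line of $\cL$ whose lift lies in $V$ lies in $Y$. Its direction $(1,v_\ell)$ belongs to the part at infinity of the projective closure of $Y$, which has dimension $g$ and degree at most $\deg Y$. By \eqref{eq:grid}, there are at most $a^g\deg Y\le M^{-r}(Ma)^g\wdeg V$ such lines.
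\end{proof}

\section{Proof of Theorem \ref{thm:lines}}\label{sec:proof}

Put $C_3=C_1C_2^N$ and $\kappa=1/(10r^2C_3)$. By Lemma~\ref{lem:range},
\begin{equation}\label{eq:small}
\max\{M,C_3\tau_N\}\le9rC_3a<q/r.
\end{equation}
At the first gap, Proposition~\ref{prop:gap} gives a non-zero element of $\I(X)$ of weighted degree at most $C_3\tau_1$. So Lemma~\ref{lem:range} also gives
\begin{equation}\label{eq:M}
M\le2C_3\tau_1/\theta.
\end{equation}

Let $X'$ be the set of lines of $X$ that are exceptional in Proposition~\ref{prop:gap} for no gap. Then $|X'|\ge\frac34|X|$. Put $t_i=\tau_{2i-1}$ for $1\le i\le r$. The least gap $c\ge2i-1$ has $\tau_c\le C_2^Nt_i$. Since ranks are integers, \eqref{eq:half} yields
\begin{equation}\label{eq:rank}
\rho_\ell(C_3t_i)\ge i\qquad\text{for all $\ell\in X'$ and $1\le i\le r$}.
\end{equation}

\begin{claim}
After removing at most $|X|/4$ lines from $X'$, and possibly replacing one $t_i$ with $i\ge2$ by $\tau_{2i-2}$, we have both \eqref{eq:rank} and
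\begin{equation}\label{eq:gain}
(t_1\cdots t_r)^2\lesssim M^r|X|/\Gamma.
\end{equation}
\end{claim}
\begin{proof}
Choose $c$ with $\tau_{c+1}=\Gamma\tau_c$. Before any change,
\[(t_1\cdots t_r)^2=M^r|X|\prod_{i=1}^r\frac{\tau_{2i-1}}{\tau_{2i}}\le M^r|X|.\]
This gives \eqref{eq:gain} if $c$ is odd, or if $\Gamma$ is bounded in terms of $r$. So assume that $c$ is even and $\Gamma$ is large. Then $c$ is a gap. Take $W$ and $f_1,\dots,f_c$ from Proposition~\ref{prop:gap}. By \eqref{eq:small} we have $\wdeg f_j<q\le pM$, so each $f_j$ has degree less than $p$ in $v$.

Consider the components of $W$ that contain a line of $X'$. On each of them $(J_y\mid J_v)$ has generic rank $c$. Call such a component {\em flat} if $J_v+\sigma J_y$ has generic rank at most $c/2$ on it.

Put $\xi=(\tau_{c+1}\cdots\tau_N)^{1/(N-c)}$, so that $\wdeg W=M^r|X|/\xi^{N-c}$. By Lemma~\ref{lem:flat}, the flat components contain at most $(\sqrt{Ma}/\xi)^{N-c}|X|$ lines. Since $\tau_j\le\xi/\Gamma$ for $j\le c$, and since $c\ge2$ and $\theta\Gamma\ge1$,
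\[\xi^N\ge\Gamma^cM^r|X|\ge\tfrac12\theta\Gamma^2(Ma)^r\ge\tfrac12\Gamma(Ma)^{N/2}.\]
So for large $\Gamma$ the flat components contain at most $|X|/8$ lines.

To the union of the non-flat components, apply Lemma~\ref{lem:special} with the coefficients in $\sigma$ of the minors of $J_v+\sigma J_y$ of size $c/2+1$. These all vanish on at most $(NC_1/\Gamma)^{1/B}|X|$ of its lines, which is at most $|X|/8$ for large $\Gamma$.

Remove both sets of lines. Every remaining $\ell\in X'$ has $\rho_\ell(C_1\tau_c)\ge c/2+1$. We may therefore replace $t_{c/2+1}=\tau_{c+1}$ by $\tau_c$, which divides $t_1\cdots t_r$ by $\Gamma$.
\end{proof}

Set $d_i=\max\{M,C_3t_i\}$. By \eqref{eq:small} and \eqref{eq:rank}, Lemma~\ref{lem:inc} applies, and \eqref{eq:M} gives $d_i\lesssim t_i/\theta$. Using $|X'|\ge|X|/2$, then \eqref{eq:gain}, and then Lemma~\ref{lem:stable}, we obtain
\[|S|\gtrsim\frac{\theta^rM^{r+1}|X|}{t_1\cdots t_r}\gtrsim M\theta^r\bigl(\Gamma M^r|X|\bigr)^{1/2}=M\bigl(\theta^{N+1}\Gamma\cdot M^r|\cL|\bigr)^{1/2}\gtrsim M(Ma)^{r/2}.\]
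This proves Theorem~\ref{thm:lines}. \qed

\section{Constructions and the case of small $m$}\label{sec:con}

Over prime fields, the construction below is essentially that of Wolff and Zhang \cite{Wol99,Zha15}. We transfer it to $\F_q$ through the trace.

\begin{lem}\label{lem:slices}
Let $\phi:\F_q^r\to\F_q^r$. If $v\mapsto\phi(v)+sv$ takes at most $w$ values for each of $m$ elements $s\in\F_q$, then $K(q,n,k,m)\le(r+1)mw$.
\end{lem}
\begin{proof}
For these $s$, the points $(s,\phi(v)+sv)$ form a set of size at most $mw$ with $m$ points on a line in each direction $(1,v)$. The union of its $r+1$ cyclic coordinate shifts is $(1,m)$-Furstenberg in $\F_q^{r+1}$. Embed this space in $\F_q^n$. Every $k$-dimensional subspace meets it in at least a line.
\end{proof}

Put $b=\lceil\sqrt p\rceil$ and $D=\{0,\dots,b-1\}\subseteq\F_p$, so that $D+bD=\F_p$.

\begin{lem}\label{lem:frac}
For real $\mu\ge1$, at least $\min\{p,3\mu\}$ elements $\lambda\in\F_p$ satisfy $|D+\lambda D|\le16\sqrt{\mu p}$.
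\end{lem}
\begin{proof}
If $16\mu>p$, every $\lambda$ does. Otherwise put $h=\lceil3\sqrt\mu\rceil\le4\sqrt\mu\le\sqrt p$. There are at least $h^2(1-\sum_{d\ge2}d^{-2})\ge3\mu$ coprime pairs $(i,j)\in\{1,\dots,h\}^2$, and their ratios $\lambda=j/i$ are distinct modulo $p$. Each has $|D+\lambda D|=|iD+jD|\le2hb\le16\sqrt{\mu p}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
If $m>q/16$, any set of $mq^r$ points will do. Suppose $q/p\le m\le q/16$, and put $\mu=mp/q$. Let $\Tr:\F_q\to\F_p$ be the trace. For $v\in\F_q$, write $\Tr v=v_0+bv_1$ with $v_0,v_1\in D$, and put $\phi(v)=v_1$.

Suppose $s\ne0$ and $\Tr(1/s)=\lambda-b$, where $\lambda$ is as in Lemma~\ref{lem:frac}. There are at least $3\mu q/p-1\ge m$ such $s$. For each of them,
\[\Tr\bigl((\phi(v)+sv)/s\bigr)=v_0+\lambda v_1\in D+\lambda D.\]
So $\phi(v)+sv$ takes at most $(q/p)\cdot16\sqrt{\mu p}=16\sqrt{mq}$ values. Applying $\phi$ in each coordinate, Lemma~\ref{lem:slices} gives $K(q,n,k,m)\le(r+1)16^rm(mq)^{r/2}$.
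\end{proof}

\begin{example}[The threshold is necessary]\label{ex:frob}
Apply $\phi(v)=-v^p$ in each coordinate. If $s$ is a non-zero $(p-1)$th power, the additive map $v\mapsto sv-v^p$ has a kernel of size $p$. There are $(q-1)/(p-1)\ge q/p$ such $s$. Hence $K(q,n,k,q/p)\le(r+1)(q/p)^{r+1}$. At this value of $m$, the formula in Theorem~\ref{thm:main} equals $p^{r/2}(q/p)^{r+1}$. Examples of this size for $q=p^2$ appear in \cite{Wol99,Zha15}.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
{\bf Lower bound.} Part 3 of Theorem~\ref{thm:known} suffices unless $\nu r=2j+1$ is odd and $m$ is large. In that case, apply Lemma~\ref{lem:proj} and then a general projection to $\F^2$. This gives $P\le|S|$ points and $L=\lceil q^r/2\rceil$ lines with at least $mL/3$ incidences. If $P>L$ we are done, since $q^r\ge p^3\ge m^3$.

Yu's theorem \cite{Yu26} states that for $P\le L$ and $p^{2j}\le L<p^{2j+2}$, the number of incidences is $O(p^jP+L+(PL)^{2/3}+PL/p^{j+1})$. Since $m$ is large and $m\le p$, this gives
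\[P\gtrsim\min\{mp^{j+1},\,m^{3/2}L^{1/2}\}\gtrsim m^{3/2}q^{r/2}.\]

\noindent{\bf Upper bound.} Write $\F_q=\F_p(\alpha)$, and let $E_0$ be the $\F_p$-span of the $\alpha^{2i}$ with $0\le i<\lfloor\nu/2\rfloor$. If $\nu$ is even, put $E=E_0^r$.

If $\nu$ is odd, then $E_0+\alpha E_0$ is the kernel of a non-zero $\F_p$-linear functional $\chi$. The map $w\mapsto(\chi(w),\chi(\alpha w))$ is onto $\F_p^2$, because $\alpha\notin\F_p$. Apply $\chi$ coordinatewise, and let $e_1,\dots,e_r$ be the standard basis of $\F_p^r$. For $1\le i\le r/2$, choose $w_i\in\F_q^r$ with $\chi(w_i)=e_{2i-1}$ and $\chi(\alpha w_i)=e_{2i}$. Put $E=E_0^r+\sum_i\F_pw_i$. If $r$ is odd, add the further summand $Dw$, where $\chi(w)=e_r$ and $\chi(\alpha w)=be_r$.

In all cases $E+\alpha E=\F_q^r$. Write $v=v_0+\alpha v_1$ with $v_0,v_1\in E$, and put $\phi(v)=v_1$. For $\lambda\in\F_p$ and $s=1/(\lambda-\alpha)$, we have $\phi(v)+sv\in s(E+\lambda E)$. If $\nu r$ is even, this set has size $q^{r/2}$. If $\nu r$ is odd, Lemma~\ref{lem:frac} gives $m$ values of $\lambda$ for which its size is at most $(q^r/p)^{1/2}\cdot16\sqrt{mp}$. Lemma~\ref{lem:slices} completes the proof.
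\end{proof}

\appendix
\section{Appendix: Proof of Lemma \ref{lem:compare}}\label{apx}

We begin with a zero-dimensional statement, proved by the B\'ezoutian argument of Scheja and Storch \cite{SS75}. It uses the following theorem of Wiebe \cite{Wie69}, valid in every characteristic. Let $\cO$ be the local ring of affine $b$-space at a point $\xi$. If $f_i=\sum_jg_{ij}(w_j-\xi_j)$, for $1\le i\le b$, generate an ideal of finite colength in $\cO$, then $\det(g_{ij})$ does not lie in that ideal.

\begin{claim}\label{claim:span}
Let $\K$ be a field, and let $f_1,\dots,f_b\in\K[w_1,\dots,w_b]$ have degree at most $t$. Every finite dimensional direct factor of the ring $Q=\K[w]/\langle f_1,\dots,f_b\rangle$ is spanned by the images of monomials of degree at most $bt$.
\end{claim}
\begin{proof}
We may assume that $\K$ is algebraically closed. Let $Q_\xi$ be the local factor of $Q$ at an isolated zero $\xi$, viewed as an ideal of $Q$. It suffices to represent each element of $Q_\xi$ by a polynomial of degree at most $bt$.

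Write $f_i(w)-f_i(w')=\sum_jg_{ij}(w,w')(w_j-w_j')$ with $\deg g_{ij}\le t$, and put $\Delta=\det(g_{ij})$. By Cramer's rule, $(w_j-w_j')\Delta=0$ in $Q\otimes Q$. Hence the map $\lambda\mapsto(\mathrm{id}\otimes\lambda)\Delta$, from the dual space $Q_\xi^*$ to $Q$, is $Q$-linear. Its image lies in $Q_\xi$, because the idempotent of $Q_\xi$ acts as the identity on $Q_\xi^*$. Each element of the image is represented by a polynomial of degree at most $bt$.

Every non-zero submodule of $Q_\xi^*$ contains a non-zero functional killed by the maximal ideal, and so contains evaluation at $\xi$. This functional maps to $\Delta(w,\xi)$, which is non-zero by Wiebe's theorem. So the map is injective, and by counting dimensions it is onto $Q_\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Put $e=N+1-b$. We first show that
\begin{equation}\label{eq:lower}
H_W(T)\ge(\deg V+\deg V')\binom{T-Nt+e}{e}.
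\end{equation}
We may assume $V$ is non-empty. If $b=0$, then $I_{\le T}=0$ and $V'$ is empty, so \eqref{eq:lower} is clear.

Otherwise let $V_i$ be the components of $V$, and let $\cO_i$ be the local ring of $\F^{N+1}$ along $V_i$. Choose general linear coordinates $z_1,\dots,z_e,w_1,\dots,w_b$, and put $\K=\F(z_1,\dots,z_e)$. The $V_i$ then correspond to distinct maximal ideals of $\K[w]$, with residue fields of degree $\deg V_i$ over $\K$. General $f_1,\dots,f_b\in I_{\le t}$ form a system of parameters in each $\cO_i$. So $\prod_i\cO_i/\langle f_1,\dots,f_b\rangle$ is a finite dimensional direct factor of $\K[w]/\langle f_1,\dots,f_b\rangle$. By Claim~\ref{claim:span}, its quotient
\[Q'=\prod_i\cO_i/\langle I_{\le T}\rangle\]
has a $\K$-basis of monomials in $w$ of degree at most $Nt$.

If the $i$th factor of $Q'$ has length one, then $I_{\le T}$ generates $\I(V_i)$ near a general point of $V_i$. That point is smooth, so the gradients have rank $b$ there. The components of $V'$ therefore have length at least two, and $\dim_\K Q'\ge\deg V+\deg V'$.

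Multiply the basis by all monomials in $z$ of degree at most $T-Nt$. The products have degree at most $T$. They are $\F$-linearly independent in $Q'$, and hence modulo $I_{\le T}$. This proves \eqref{eq:lower}.

Finally, with $e'=N+1-c$,
\[\binom{T-Nt+e}{e}\ge\Bigl(1-\frac NR\Bigr)^{N+1}\binom{T+e}{e}\ge\Bigl(1-\frac NR\Bigr)^{N+1}\Bigl(\frac T{N+1}\Bigr)^{c-b}\binom{T+e'}{e'}.\]
Comparing \eqref{eq:lower} with Theorem~\ref{thm:chardin} gives the lemma.
\end{proof}

\end{document}
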